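\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\ra{\rightarrow}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pf}{\mathrm{perf}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\newtheorem*{theorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Selmer sections over function fields]{The section conjecture for Selmer sections over global function fields}
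\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-isotrivial smooth projective curve of genus at least two over a global function field $K$. We prove that a section of the \'etale fundamental group of $X$ which comes from a local point at almost every place comes from a unique point of $X$ over the perfect closure of $K$. There is no restriction on the characteristic and no hypothesis on Tate-Shafarevich groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$ and let $A$ be an abelian variety over $K$, with dual $A^t$. For every positive integer $m$, Gonz\'alez-Avil\'es and Tan \cite{GT} established an exact sequence
$$
0\ra T_m\mathrm{Sel}(A)\ra\prod_{\text{all $v$}}A(K_v)^{\wedge}\ra H^1(K,A^t)(m)^{*}.
$$
Thus a family of local points which obeys all reciprocity laws comes from a global cohomology class. Rational points account for all such classes if the Tate-Shafarevich group is finite, which is not known.

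Now let $X$ be a smooth, projective, geometrically connected curve of genus $g\geq2$ over $K$. The part of the global classes is then played by the continuous sections of
\begin{equation}\label{fund}
1\ra\pi_1(X_{\Kb})\ra\pi_1(X)\ra G_K\ra1,
\end{equation}
up to conjugation by $\pi_1(X_{\Kb})$. Each point $P$ of $X$ over the perfect closure $K^{\pf}$ defines a section $s_P$, and Grothendieck's section conjecture asks whether there are others. A section $s$ is called a {\it Selmer section} if, for all but finitely many places $v$, its restriction to $G_{K_v}$ is conjugate to the section of a point $x_v\in X(K_v^{\pf})$. We settle the conjecture for these sections.

\begin{theorem}
Assume that $X$ is not isotrivial. Then $P\mapsto s_P$ is a bijection from $X(K^{\pf})$ onto the set of conjugacy classes of Selmer sections of \eqref{fund}.
\end{theorem}

\begin{corollary}
If $X$ is not isotrivial and $X(K^{\pf})$ is empty, then there is a connected finite \'etale Galois cover of $X_{\Kb}$, no $K$-model of which has points over all completions of $K$.
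\end{corollary}

The hypothesis on $X$ is needed. On a constant curve, the images of a non-constant point under the powers of Frobenius accumulate at uncountably many Selmer sections.

The sequence of \cite{GT} was obtained with a view to the work of Poonen and Voloch \cite{PV}. Building on that work, Creutz and Voloch \cite{CV2} proved that the Brauer-Manin set of a non-isotrivial curve equals $X(K)$. This is the closest earlier result. Its proof descends along multiplication by $p^n$ on the Jacobian, which is not \'etale, so it does not apply to sections of \eqref{fund}. We use only \'etale covers, and only the residues of the points $x_v$. For constant curves, the corresponding question is formulated and partly answered in \cite{CV1}. Over number fields, Selmer sections correspond to adelic points which survive finite descent \cite{HS,St}, and all sections are Selmer according to the preprint \cite{OA}. There the analogue of the Main Theorem is open in general.

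The proof has three parts. First we show that, for many rational functions $F$ on $X$, the Kummer sheaves of $F$ are congruent modulo $p$ to combinations of {\it unramified} $\ell$-adic sheaves. These can be pulled back by $s$. Next we pass to crystalline companions and deduce that the residues of $F(x_v)$ are the values of a product of elements of $K$ with profinite exponents. Finally we show, with the Cartier operator, that such exponents are combinations of profinite powers of $p$. This forces $s$ to be geometric or $X$ to be isotrivial.

Several ideas are borrowed. Families of ramified covers go back to Kodaira and Parshin, and are applied to Selmer sections in \cite{BS}. The control of their $p$-ranks by a theta divisor is due to Raynaud \cite{Ra} and Tamagawa \cite{Ta}. The central extension in Proposition \ref{unit} occurs in Mochizuki's theory of cuspidalization \cite{Mo}. Reading digits with the Cartier operator is familiar from Christol's theorem, and recovering a curve from linear equivalence is in the spirit of \cite{Zi}. Lemma \ref{finite} adapts arguments of Stoll \cite{St} and Serre \cite{Se}.

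\section{Settings and notations}

Let $\F=\F_q$ be the field of constants of $K$. The curve $X$ is {\it isotrivial} if $X_{\Kb}$ can be defined over $\Fb$. Throughout, $U$ is a nonempty affine open subset of the complete curve of $K$, over which $X$ extends to a smooth proper curve $\cX\ra U$ whose Jacobian $J$ has constant $p$-rank. We shrink $U$ when necessary. We write $\phi_y$ for a Frobenius element at a point $y$ with finite residue field, and $\mathrm{Fr}$ for the $q$-power map on $U(\Fb)$. Put $\Zh'=\prod_{\ell\neq p}\Z_\ell$. An element $u\in\cO(U)^*\otimes\Zh'$ has a value $u(t)\in\Fb^{\,*}$ at each $t\in U(\Fb)$.

Let $T=\varprojlim J[n](\Kb)=\pi_1(X_{\Kb})^{\mathrm{ab}}$. As the $p$-rank is constant, $\pi_1(\cX)$ has a quotient which is an extension of $\pi_1(U)$ by $T$. For a closed point $t$ of $U$, Lang's isogeny gives
\begin{equation}\label{lang}
T/(\phi_t-1)T\simeq J(k(t)),
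\end{equation}
and the Frobenius elements of $y,y'\in\cX_t(k(t))$ differ by $y-y'$. In particular $P\mapsto s_P$ is injective.

Fix a Selmer section $s$. The reductions of the $x_v$ define a Galois-equivariant map $t\mapsto x_t$ from $U(\Fb)$ to $\cX(\Fb)$, and $s$ induces a map $\pi_1(U)\ra\pi_1(\cX)$ which takes $\phi_t$ to a conjugate of $\phi_{x_t}$. If $L/K$ is finite and $Y\ra X_L$ is a connected finite \'etale cover with $s(G_L)\subset\pi_1(Y)$, then $s|_{G_L}$ is a Selmer section of $Y$ whose local points lie over the $x_v$.

Fix a prime $\ell\neq p$ and embeddings of $\overline{\Q}$ in $\overline{\Q}_\ell$ and $\mathbb{C}_p$. A lisse $\overline{\Q}_\ell$-sheaf is {\it integral} if its Frobenius eigenvalues are algebraic integers. Those which are $p$-adic units are its {\it unit roots}. We shall use the following known results.

\smallskip
(A) An integral sheaf $\cF$ on a smooth connected curve over a finite field has a companion $F$-isocrystal with the same Frobenius eigenvalues \cite[\S4.4]{Ab}. By the standard theory of slopes (see \cite{Ke2}), only finitely many slopes occur, and the number of unit roots attains its maximum on a dense open set. On that set the unit roots are the Frobenius eigenvalues of a continuous $p$-adic representation $V(\cF)$ of the fundamental group.

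\smallskip
(B) Let $\cE$, $\cE^\dagger$ and $\mathcal R$ be the Amice, bounded Robba and Robba rings. On $(\varphi,\nabla)$-modules, base change from $\cE^\dagger$ to $\cE$ is fully faithful \cite[Theorem 5.1]{Ke1}. If a nonzero module $Q$ over $\cE^\dagger$ embeds in a unit-root module $N$ over $\cE$, then the largest slope of $Q\otimes\cE$ is $0$, with multiplicity at most $\dim_{\cE}N$ \cite[Theorem 2.14]{Ts}.

\smallskip
(C) Let $C$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed field of characteristic $p$. Let $\Theta\subset\mathrm{Pic}^0C$ be the set of $\mathcal M$ for which Frobenius $R\Gamma(\mathcal M)\ra R\Gamma(\mathcal M^p)$ is not a quasi-isomorphism. Then $\Theta$ is the support of a symmetric divisor algebraically equivalent to $p-1$ times the classical theta divisor \cite[\S4]{Ra}. It has at most $(p-1)g$ components, so the group $\Xi$ of translations preserving it is killed by $h_0=(p-1)\cdot((p-1)g)!$.

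\smallskip
(D) Let $\cC$ be the $q$-th power Cartier operator, so that $\cC(f^q\omega)=f\,\cC\omega$. If $f\in\cO(U)$ and $\omega\mapsto\cC^k(f\omega)$ is locally nilpotent on $\Omega^1(U)$, then $\sum_{t\in U(\F_{q^k})}f(t)=0$. This is the fixed point formula of \cite{Fu} for the endomorphism $a\mapsto fa^{q^k}$ of $\cO(-D)$, where $D$ is a large divisor at infinity, combined with Serre duality.

\section{Proof of the Main Theorem}

\begin{lemma}\label{finite}
If the closure in $\cX$ of a finite subscheme $Z\subset X$ contains $x_t$ for almost all $t$, then $s$ is conjugate to $s_P$ for some $P\in X(K^{\pf})$.
\end{lemma}

\begin{proof}
Let the points $z_i$ of $Z(\Kb)$ be rational over the finite extension $L$, and let $c_i\in H^1(L,T)$ be the difference of $s$ and $s_{z_i}$. By \eqref{lang}, for almost every Frobenius element $\phi$, some $c_i(\phi)$ lies in $(\phi-1)T$. Let $S$ be a finite set of primes, $T_S=\prod_{l\in S}T_l$, and $G'$ the kernel of $G_L\ra\mathrm{GL}(T_S)$. By Chebotarev's theorem, $G'$ is the union of the kernels of the homomorphisms $c_i\colon G'\ra T_S$. One of these kernels has finite index, and so equals $G'$, since $T_S$ is torsion-free.

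For $l\in S$, let $\Gamma_l$ be the image of $G_L$ in $\mathrm{GL}(T_l)$. The kernel of $G_L/G'\ra\Gamma_l$ has an open subgroup of order prime to $l$, so the $l$-component of this $c_i$ comes from $H^1(\Gamma_l,T_l)$. That group is torsion. Indeed, $H^1(\Gamma_l,T_l\otimes\Q)$ embeds in the $\Gamma_l$-invariants of $H^1(\mathrm{Lie}\,\Gamma_l,T_l\otimes\Q)$. The eigenvalues of a Frobenius element on $T_l$ are Weil numbers of one nonzero weight, also for $l=p$, so it has no eigenvalue $1$ on $\mathrm{Hom}(\mathrm{Lie}\,\Gamma_l,T_l\otimes\Q)$.

Letting $S$ grow, we find one $i$ such that every component of $c_i$ is torsion. The torsion of $H^1(L,T_l)$ is $J(L^{\pf})[l^\infty]$, which is zero for almost all $l$. So $c_i$ is the Kummer class of a torsion point. By \eqref{lang}, almost all $x_t$ are the reductions of a single point $P\in\mathrm{Pic}^1_X(L^{\pf})$. Hence $P$ lies on $X$. Its conjugates over $K$ have the same reductions, so $P\in X(K^{\pf})$.

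The same argument applies to each connected finite \'etale cover $Y\ra X$ with $s(G_K)\subset\pi_1(Y)$. It gives compatible points of $Y(K^{\pf})$ above $P$, which means that $s$ is conjugate to $s_P$.
\end{proof}

From now on we assume that
\begin{equation}\label{star}
\text{no finite subscheme $Z$ as in Lemma \ref{finite} exists,}
\end{equation}
and we shall show that $X$ is isotrivial. We may replace $K$ by a finite extension and $X$ by a cyclic \'etale cover of odd prime degree different from $p$, to which $s$ lifts. Thus we assume that $\F\supset\F_{p^2}$ and that $X$ has a fixed-point-free automorphism $\tau$ of odd prime order. Then $X$ is not hyperelliptic, since otherwise $\tau$ would preserve a fibre of the hyperelliptic map.

\medskip
{\it Sheaves modulo $p$.} Let $R$ be a $p$-adically complete flat lift of $\cO(U)$, and lift $(\cX,\tau)$ to a smooth projective curve $\fX$ over $R$. Note that $\pi_1(\fX)=\pi_1(\cX)$. Let $\fX^{[n]}$ be the scheme of $n$-tuples of distinct points of $\fX/R$, for $n\geq1$. A {\it configuration cover} is a finite \'etale scheme $\fY$ over some $\fX^{[n]}$. We write $Y$ for its reduction modulo $p$. A {\it projection} is a composite of finite \'etale maps and of punctured curves $\fY\times_{\fX^{[n]}}\fX^{[n+1]}\ra\fY$. As $R$ is regular of generic characteristic zero, the functors $R^if_!$ preserve lisse sheaves when $f$ is a projection \cite[4.7.1]{Ka}. This is the only purpose of the lift. They also preserve integrality \cite[XXI, 5.2.2]{DK}.

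For an integral sheaf $\cF$ on $\fY$, let $[\cF]$ be the function which assigns to a closed point of $Y$ the sum, in the group ring $\Z[\Fb^{\,*}]$, of the residues of the unit roots. A virtual constructible $\Fb$-sheaf on $Y$ defines a function of the same kind, with which we identify it. So does a constructible function $Y\ra\Z$. Call $\cF$ {\it admissible} if $[\cF]$ is a virtual constructible $\Fb$-sheaf, and let $\Lambda(Y)$ be the group generated by such $[\cF]$. A constructible subset of $Y$ is {\it definable} if its indicator function lies in $\Lambda(Y)$.

\begin{lemma}\label{def}
{\rm(a)} The groups $\Lambda(Y)$ are $\lambda$-rings. They are stable under inverse images, and under $Rf_!$ for projections $f$.

{\rm(b)} The level sets of the rank of an element of $\Lambda(Y)$ are definable.

{\rm(c)} Definable sets are stable under Boolean operations. The image of a definable set $A$ under a projection $f$ is definable if $f|_A$ has finite fibres, or if the target of $f$ is a cover of $\fX^{[n]}$ with $n\geq2$.
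\end{lemma}

\begin{proof}
(a) The map $\cF\mapsto[\cF]$ commutes with tensor products, exterior powers and inverse images. The trace formula holds for $\Fb$-sheaves in characteristic $p$ \cite[Fonctions $L$ mod $\ell^n$, Th\'eor\`eme 2.2]{De1}. Comparing $L$-functions of fibres gives $\sum(-1)^i[R^if_!\cF]=Rf_![\cF]$. If $f$ is finite \'etale or a punctured curve, only one term on the left can be nonzero. So each $R^if_!\cF$ is admissible.

(b) The eigenvalues of a constructible $\Fb$-sheaf have bounded order. A suitable Adams operation therefore sends $\alpha\in\Lambda(Y)$ to its rank function $\rho$. The indicator function of a level set is an integral combination of the functions $\binom{\rho}{j}=\lambda^j\rho$.

(c) The first claim is clear. The rank of $Rf_!1_A$ is the Euler characteristic, with compact support and coefficients in $\F_p$, of the fibres of $A$. For a finite fibre this is its cardinality. For the complement of $n\geq2$ points in a projective curve of $p$-rank $\gamma$ it is $1-\gamma-n<0$. In both cases it vanishes only for empty fibres. Apply (b), in the second case to each step of $f$ in turn.
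\end{proof}

A finite Galois-stable set $H\subset X(\Kb)$ is a {\it Hasse set} if, after shrinking $U$, there is an admissible sheaf $\mathcal N$ on $\fX$ with no unit root on the closure of $H$ and exactly one elsewhere. We denote the closure by $H$ too. Hasse sets are definable, and tensor products show that they are stable under finite unions. By (A) applied to $s^*\mathcal N$, and by \eqref{star},
\begin{equation}\label{avoid}
x_t\notin H\quad\text{for almost all $t$.}
\end{equation}

Let $\cF$ be admissible on $\fX$, with generically $r$ unit roots. By (A), applied to curves in $\cX$, it has at most $r$ everywhere. Using $\bigwedge^r\cF$, we see that the locus where it has fewer is a Hasse set, after shrinking $U$. The indicator function of a definable set is a difference of two such unit root counts. Hence {\it a definable subset of $\cX$ which is not dense lies in a Hasse set}, after shrinking $U$.

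\medskip
{\it Kummer classes.} Let $C$ be a geometric fibre of $\cX$ and let $N=p^k-1$, with $k$ even. A $\mu_N$-torsor on an open subset of $C$ is given by an $N$-th root of a function $f$. We identify it with the $\Q$-divisor $\Delta=N^{-1}\dv f$, modulo principal divisors, and call it a {\it Kummer class}. It is {\it ordinary} if all the Frobenius maps
\begin{equation}\label{frob}
H^1(C,\cO(\lfloor p^i\Delta\rfloor))\ra H^1(C,\cO(\lfloor p^{i+1}\Delta\rfloor)),\qquad i\geq0,
\end{equation}
are bijective.

Suppose that for each $i$ we have $\lfloor p^{i+1}\Delta\rfloor-p\lfloor p^i\Delta\rfloor=(p-1)E_i$, with $E_i$ reduced and effective of fixed degree $n>0$. Then
$$
m_i(\Delta)=\lfloor p^i\Delta\rfloor+E_i
$$
has degree zero, and \eqref{frob} is the map $H^1(\mathcal M(-E_i))\ra H^1(\mathcal M^p(-E_i))$ for $\mathcal M=\cO(m_i(\Delta))$. Frobenius is bijective on the fibres at $E_i$. Therefore
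\begin{equation}\label{ord}
\Delta\text{ is ordinary}\iff m_i(\Delta)\notin\Theta\text{ for all }i.
\end{equation}
Both the hypothesis and the $m_i$ are additive for classes whose fractional parts have disjoint supports. Adding an integral $N$-torsion class $\epsilon$ adds $p^i\epsilon$ to $m_i$.

We need two cases. Let $E,E'$ be disjoint reduced effective divisors of degree $n$, and let $\mu$ be a divisor of degree zero. A Kummer class
$$
\Delta=\tfrac{p-1}{N}(E-E')+\mu
$$
is called {\it elementary} of type $(E,E')$. Here $E_i=E'$ and $m_i=p^i\mu$ for $0\leq i\leq k-2$, while $E_{k-1}=E$ and $m_{k-1}=p^{k-1}\mu+E-E'$. A class
$$
\Delta=\tfrac{1}{p+1}(E-E')+\mu\qquad\text{with }(p+1)\Delta\sim0
$$
is called {\it auxiliary} of type $(E,E')$. Here the $E_i$ alternate between $E'$ and $E$, and $m_i\sim(-1)^i\mu$.

Torsors on the complement of a tuple of points, trivialized at one further point $y$, are parametrized by a configuration cover. The fractional part of $\Delta$ has locally constant coefficients on it. After adjoining $\mu_N$, the universal torsor gives admissible sheaves of rank one on the universal punctured curve. By Artin-Schreier theory, the dimension of $H^1_c$ of the appropriate $\Fb$-sheaf is the stable rank of the maps \eqref{frob}, plus the number of unramified punctures. In the cases above, this stable rank is at most $g-1+n$, with equality exactly for ordinary classes. So ordinarity is a definable condition.

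Call an elementary class $\Delta$ {\it neutral} if $\Delta+\Delta'$ is ordinary for every ordinary auxiliary class $\Delta'$ of degree $n=2g+1$ whose type is disjoint from that of $\Delta$ and from $y$.

\begin{lemma}\label{neutral}
Neutrality is definable. If $E\sim E'$, then $\frac{p-1}{N}(E-E')$ is neutral. If $\frac{p-1}{N}(E-E')+\mu$ is neutral, then $h_0\mu\sim0$ and $h_0(E-E')\sim0$.
\end{lemma}

\begin{proof}
Lemma \ref{def}(c) allows the quantifier over $\Delta'$. Divisors of degree $2g+1$ are very ample, so every $\mu'\in\mathrm{Pic}^0C$ occurs as $m_0(\Delta')$ for some auxiliary class with disjoint type. By \eqref{ord} and the symmetry of $\Theta$, the class $\Delta$ is neutral if and only if translation by each $m_i(\Delta)$ maps the complement of $\Theta$ into itself. This means that all $m_i(\Delta)$ lie in $\Xi$. Now use the formulas for the $m_i$ and (C).
\end{proof}

Let $\mathcal H\subset X(\Kb)$ be the union of all Hasse sets. For general $(a_0,\dots,a_g,b_0)\in X(\Kb)^{g+2}$ there is a unique effective divisor $b_1+\dots+b_g$ with $\sum a_i\sim\sum b_i$. The $2g+2$ points are distinct, and $(b_0,\dots,b_g)$ is general. Let $W\subset X_{\Kb}^{2g+2}$ be the union of those components of the locus $\sum a_i\sim\sum b_i$ which dominate the first $g+2$ factors.

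\begin{lemma}\label{hasse}
{\rm(a)} Every finite subset $Z$ of $X(\Kb)$ is disjoint from some nonempty Hasse set.

{\rm(b)} The set $\mathcal H^{2g+2}$ meets some component $W_0$ of $W$ in a Zariski dense subset.
\end{lemma}

\begin{proof}
(a) We may assume that $Z$ is nonempty and Galois-stable. The auxiliary classes of type $(x,\tau x)$, trivialized at $\tau^2x$, form the finite \'etale cover $X'\ra X$ of pairs $(x,\mu)$ with $(p+1)\mu\sim\tau x-x$. The map $\mu\colon X'\ra J$ is not constant.

Let $M$ be a large integer prime to $p$. A fixed divisor $D\subset J$ contains $O(M^{2g-2})$ points of $J[M]$, because their number is at most the multiplicity of $[M]_*D$ at $0$, hence at most its degree. As $p$ has order less than $M$ modulo $M$, there is $\epsilon\in J[M](\Kb)$ such that $\pm\mu+p^i\epsilon\notin\Theta$ for all $i$ and all $(x,\mu)$ above $Z$.

Consider the classes $\Delta+\epsilon'$, with $\Delta$ in $X'$ and $\epsilon'$ conjugate to $\epsilon$. Take $R^1f_!$ of their universal sheaf and push it down to $\fX$. By \eqref{ord}, the result has fewer than its maximal number of unit roots exactly at those $x$ for which some $(-1)^i\mu+p^i\epsilon'$ lies in $\Theta$. This locus avoids $Z$, so it is a Hasse set. It is nonempty because $\Theta$ is ample.

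(b) By (a), we can successively choose nonempty Hasse sets $H_0,\dots,H_{g+1}$ whose product avoids any given proper closed subset of $X_{\Kb}^{g+2}$. We may thus assume that its points $(a_0,\dots,a_g,b_0)$ are general, and that $h^0(\sum a_i-b_0+e)=1$ for all $e\in J[h_0](\Kb)$.

Consider the tuples $(a,b)$ of distinct points with $(a_0,\dots,a_g,b_0)\in\prod H_i$ for which a neutral class of type $(\sum a_i,\sum b_i)$ exists, with $k=2$. By Lemma \ref{neutral} they form a definable set, which contains the tuples with $\sum a_i\sim\sum b_i$ and has finite fibres over a dense open subset of $U$. Its image under each coordinate is definable and not dense, so it lies in a Hasse set. Hence the image of $W\cap\mathcal H^{2g+2}$ in $X_{\Kb}^{g+2}$ is dense.
\end{proof}

Regard Hasse sets as reduced divisors on $X_{\Kb}$, and let $\mathcal D$ be the group they generate. Let $\mathcal U$ be the group of $F\in K(X)^*$ whose divisor on $X_{\Kb}$ lies in $\mathcal D$. By the Mordell-Weil theorem, $\mathcal D/\dv\mathcal U$ has finite rank. So the restriction of $\mathcal D$ to the set of points at which no $F\in\mathcal U$ has a zero or pole has finite rank too. Therefore
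\begin{equation}\label{supp}
\text{almost every point of $\mathcal H$ is a zero or pole of some $F\in\mathcal U$.}
\end{equation}
As $\mathcal H$ is infinite, $\mathcal U/K^*$ has infinite rank.

\begin{proposition}\label{char}
Let $F\in\mathcal U$. There is $h\geq1$ such that, for every power $Q$ of $q$, some continuous character $\xi_Q\colon G_{K\F_Q}\ra\F_Q^*$ satisfies
\begin{equation}\label{xi}
\xi_Q(\phi_t)=\Nm_{k(t)/\F_Q}F(x_t)^h
\end{equation}
for almost all closed points $t$ of $U_{\F_Q}$.
\end{proposition}

\begin{proof}
We may assume that $F$ is not constant. Extend the constants to $\F_Q$ and put $N=Q-1$. Write
$$
\dv F=\sum_{j=1}^n n_jz_j=\sum_{i=1}^m(z_{\alpha_i}-z_{\beta_i}),
$$
with no cancellation on the right. Note that $m\geq2$. Fix a nonempty Hasse set $H'$ disjoint from the $z_j$.

We define a set $A$ of data $(z_1,\dots,z_n,y,\Delta)$ on the fibres of $\cX$. The $z_j$ are now any distinct points at which $F$ has order $n_j$, the point $y$ lies in $H'$, and $\Delta$ is a Kummer class. We require that there exist reduced divisors $D_1,\dots,D_m=D_0$ of degree $2g+1$, disjoint from each other and from the given points, such that $\Delta$ is a sum of neutral classes of types
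$$
(z_{\alpha_i}+D_{i-1},\ z_{\beta_i}+D_i),\qquad1\leq i\leq m.
$$
The order of $F$ is a function in $\Lambda(\cX)$. So $A$ is definable, by Lemmas \ref{def} and \ref{neutral}.

By Lemma \ref{neutral}, each $\Delta$ in $A$ has the form $\frac{p-1}{N}\dv F+\mu$ with $h_0\mu\sim0$. The value $\mu=0$ occurs: take general divisors with $D_i\sim D_{i-1}+z_{\alpha_i}-z_{\beta_i}$. Hence the general fibre of $A\ra U$ has $d$ geometric points, where $1\leq d\leq d_0=n!\,|H'|\,h_0^{2g}$.

Over $A$, the $h_0$-th power of the universal torsor is the Kummer torsor of $(F(x)/F(y))^{(p-1)h_0}$, where $x$ is the variable point. Indeed, the two are geometrically isomorphic and both are trivialized at $y$. Multiply the associated rank one sheaf by $1_A$ and push it forward along the projection to $x$. This gives $\alpha\in\Lambda(\cX)$. Away from a Hasse set and finitely many fibres, $\alpha$ is the Kummer sheaf of $F^{(p-1)h_0}$ tensored with a lisse sheaf of rank $d$ from $U$. So the product of its eigenvalues at $x_t$ is $\Nm F(x_t)^{(p-1)h_0d}$ times the value of a Galois character at $\phi_t$, for almost all $t$, by \eqref{avoid}.

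On the other hand $\alpha=[\cF_1]-[\cF_2]$, with $\cF_1,\cF_2$ lisse on all of $\cX$. By (A), the same product is, for almost all $t$, the value at $\phi_t$ of the reduction of $\det V(s^*\cF_1)/\det V(s^*\cF_2)$. Thus $h=(p-1)h_0\cdot d_0!$ will do.
\end{proof}

\medskip
{\it The exceptional places.} The exceptions to \eqref{xi} depend on $Q$. We now remove this dependence.

\begin{lemma}\label{local}
Let $\cF$ be an integral sheaf on $U$ and let $G_0\subset G_K$ be a decomposition group at a closed point $t_0$. Up to semisimplification, $V(\cF)|_{G_0}=V_0\oplus V'$, where $V_0$ is unramified, its Frobenius eigenvalues are the unit roots at $t_0$, and no irreducible constituent of $V'$ has finite image.
\end{lemma}

\begin{proof}
The companion gives a $(\varphi,\nabla)$-module $M$ over $W(k(t_0))[[z]][1/p]$, with $\varphi(z)=z^p$, on which the coefficient field acts. Let $M_0$ be its fibre at $z=0$. By Dwork's trick, $M$ is isomorphic on the open unit disc to the constant module $M_0$, via $m\mapsto\lim\varphi^n\iota\varphi^{-n}m$ for any linear lift $\iota$. The generic slopes are nonnegative, so the powers of $\varphi$ are bounded for the Gauss norm. The limit is therefore bounded on the slope zero part of $M_0$. That part thus spans a constant submodule of $M$, which accounts for $V_0$.

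Let $M'$ be the dual of the quotient, extended to $\cE^\dagger$. Then $M'\otimes\mathcal R$ is constant with negative slopes, and the slope zero quotient $N_0$ of $M'\otimes\cE$ corresponds to the dual of $V'$. Suppose that $V'$ has a constituent with finite image. After a finite separable extension of the local field, $N_0$ has quotients $N_2\twoheadrightarrow N_1$ whose kernel is the trivial module $\cE$.

Let $Q_i$ be the image of $M'$ in $N_i$. The map $Q_i\otimes\cE\ra N_i$ is onto, so by (B) it identifies $N_i$ with the slope zero quotient of $Q_i\otimes\cE$. Hence $P=\ker(Q_2\ra Q_1)$ admits a nonzero map $P\otimes\cE\ra\cE$. By full faithfulness there is a nonzero map $P\ra\cE^\dagger$. But $P\otimes\mathcal R$ is a subquotient of $M'\otimes\mathcal R$, so it is constant with negative slopes. This is a contradiction.
\end{proof}

Let $\sigma\in G_0$ be any lift of $\phi_{t_0}$. We write $t_n\ra\sigma$ if the $t_n$ are distinct closed points of $U$ and, in each finite quotient of $G_K$, the element $\phi_{t_n}$ is conjugate to $\sigma$ for large $n$. Such sequences exist by Chebotarev's theorem. We evaluate class functions on fundamental groups at points by means of Frobenius elements.

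\begin{lemma}\label{cont}
Let $H$ be a Hasse set, defined by a sheaf $\mathcal N$ over $U$. Assume that $H$ is a disjoint union of sections $z$ and that $x_t\notin H$ for all $t\in U$. Let $c\colon\pi_1(\fX^{[2]})\ra\overline{\Q}$ be a locally constant class function, and put $\theta(t)=\sum_{z\in H}c(x_t,z_t)$. If $t_n\ra\sigma$, then $\theta(t_n)=\theta(t_0)$ for large $n$.
\end{lemma}

\begin{proof}
We may assume that $c$ is the character of a sheaf $\mathcal K$ with finite monodromy. With $f_1,f_2\colon\fX^{[2]}\ra\fX$ the projections, put
$$
\cF=s^*R^1f_{1!}\mathcal K,\qquad\cF_m=s^*R^1f_{1!}(\mathcal K\otimes f_2^*\mathcal N^{\otimes m!}).
$$
The characteristic polynomials of $\mathcal N$ have coefficients in one number field \cite{De2}. Its unique unit root at a point outside $H$ therefore lies in a fixed $p$-adic field, and its $m!$-th power tends to $1$ uniformly. Comparing $L$-functions modulo the maximal ideal, we get
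\begin{equation}\label{cong}
[\cF_m]_t=[\cF]_t+\sum_{z\in H}[\mathcal K]_{(x_t,z_t)}
\end{equation}
for all $t$, once $m$ is large.

We need a $p$-adic form of this. Let $a_m(t,d)$, $a(t,d)$ and $\theta(t,d)$ be the sums of the $d$-th powers of the unit roots of $\cF_{m,t}$, $\cF_t$ and $\bigoplus_z\mathcal K_{(x_t,z_t)}$. We claim that
\begin{equation}\label{lim}
a_m(t,d)\ra a(t,d)+\theta(t,d)\quad\text{as $m\ra\infty$, uniformly in $t$ and $d$.}
\end{equation}
Let $m$ be so large that the $m!$-th powers of the unit roots of $\mathcal N$ are within $\varepsilon$ of $1$. Apply the trace formula on $\cX_t\setminus\{x_t\}$ over the extension of degree $d$ of $k(t)$. For fixed $t$ and $m$, the contribution of non-unit eigenvalues to either side tends to zero as $d\ra\infty$, since the positive slopes of $\mathcal N$ on $\cX_t$ are bounded below by (A). So the two sides of \eqref{lim} are within $\varepsilon$ for large $d$. They are sums of powers of units, so replacing $d$ by $d+j!$ and letting $j\ra\infty$ gives the same bound for every $d$.

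By \eqref{cong}, the numbers of unit roots of $\cF$ and of all $\cF_m$ are maximal on the same open set $U^0$. By \eqref{lim} and Chebotarev's theorem, $\tr V(\cF_m)-\tr V(\cF)$ converges uniformly to a class function $\widetilde\theta$ with $\widetilde\theta(\phi_t)=\theta(t)$ for $t\in U^0$. As $\theta$ takes finitely many values, $\widetilde\theta$ factors through a finite quotient.

Let $V'_m$ and $V'$ be given by Lemma \ref{local} for $\cF_m$ and $\cF$ at $t_0$. They have the same dimension, by \eqref{cong}. Let $\theta_0$ be the unramified character of $G_0$ with $\theta_0(\phi_{t_0}^d)=\theta(t_0,d)$. By \eqref{lim} at $t_0$,
$$
\tr V'_m\ra\tr V'+\widetilde\theta-\theta_0\quad\text{on }G_0.
$$
The limit is a pseudo-character, so it is the trace of a semisimple representation $V''$ over $\mathbb{C}_p$ with $\dim V''=\dim V'$ \cite[Theorem 1]{Tay}. Now $\widetilde\theta-\theta_0$ is a combination of characters with finite image, and $V'$ has no such constituent. By linear independence of characters, each constituent of $V'$ has the same multiplicity in $V''$. Comparing dimensions gives $\tr V''=\tr V'$. Hence $\widetilde\theta(\sigma)=\theta(t_0)$.
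\end{proof}

\begin{proposition}\label{unit}
Let $F\in\mathcal U$. After shrinking $U$, there are $h\geq1$ and $u\in\cO(U)^*\otimes\Zh'$ such that $F(x_t)^h=u(t)$ for all $t\in U(\Fb)$.
\end{proposition}

\begin{proof}
We may assume that $F$ is not constant. We may also replace $K$ by a finite extension, and take the norm of $u$ afterwards. Let $H$ be a Hasse set containing the zeros and poles of $F$. By \eqref{avoid} we can arrange that the hypotheses of Lemma \ref{cont} hold, that $\dv F=\sum_{z\in H}n_zz$ on $\cX$, and that $\mathrm{Pic}\,U=0$. We now keep $U$ fixed.

We claim that $\xi_Q$ is unramified and satisfies \eqref{xi} at {\it every} closed point $t_0$ of $U_{\F_Q}$. Extend the constants to $\F_Q$, put $N=Q-1$, and let $t_n\ra\sigma$. As $\sigma$ is an arbitrary lift of $\phi_{t_0}$, it suffices to prove that
\begin{equation}\label{goal}
\Nm F(x_{t_n})=\Nm F(x_{t_0})\quad\text{for large }n.
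\end{equation}

The centralizer of $\phi_{t_0}$ in $\pi_1(U)$ is the closed subgroup it generates. Otherwise two distinct points above $t_0$ on some connected finite \'etale cover of $U$ would have the same Frobenius class, whereas Artin-Schreier characters separate the points of an affine curve. With \eqref{lang}, it follows that the points $z_{t_0}$, for $z\in H$, have distinct Frobenius classes in $\pi_1(\cX)$. We can therefore isolate each $z$ in Lemma \ref{cont}, by multiplying $c$ by a class function of the second coordinate. Thus, for every $c$ and every $z\in H$,
\begin{equation}\label{single}
c(x_{t_n},z_{t_n})=c(x_{t_0},z_{t_0})\quad\text{for large }n.
\end{equation}

Take the fundamental group of a geometric fibre of $\fX^{[2]}$. Let $\Pi_0$ be its largest quotient which is prime to $p$, nilpotent of class two, and in which the inertia group $I$ of the diagonal is killed by $N$. Since $\fX^{[2]}$ has a section, $\pi_1(\fX^{[2]})$ has a quotient $\Pi$ which is an extension of $\pi_1(U)$ by $\Pi_0$ \cite[XIII, \S4]{Gr}. The group $I$ is central in $\Pi$, and it has order exactly $N$. The latter can be checked over $\mathbb C$. There the class of the diagonal is a sum of products of classes of degree one, so the associated circle bundle has a Heisenberg quotient modulo $N$ in which the fibre has order $N$.

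Let $\phi\in\Pi$ be a Frobenius element at $(x_{t_0},z_{t_0})$. The elements $\zeta\phi$, for $\zeta\in I$, are pairwise non-conjugate. Indeed, suppose that $e\phi e^{-1}=\zeta\phi$. By the remark on centralizers we may assume that $e\in\Pi_0$. The two graded pieces of $\Pi_0/I$ are torsion-free, of weights $-1$ and $-2$, so $\phi$ fixes no nontrivial element of $\Pi_0/I$. Hence $e\in I$ and $\zeta=1$.

Let $\kappa$ be the Teichm\"uller lift of the Kummer character of $F$ on $\pi_1(\cX\setminus H)$. On the inertia group along $z$, identified with $I$, it equals $\chi^{n_z}$ for a fixed faithful character $\chi$ of $I$. By the last paragraph, there are locally constant class functions $c_z$ on $\Pi$, whose values are roots of unity or zero, with $c_z(\zeta e)=\chi(\zeta)c_z(e)$ and $c_z(x_{t_0},z_{t_0})=1$. With the convention that all powers of $0$ are $0$, the class function
$$
\kappa(x)^{-1}\prod_{z\in H}c_z(x,z)^{n_z}
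$$
on $\pi_1(\cX\setminus H)$ is invariant under translation by the inertia groups along $H$. By purity it factors through $\pi_1(\cX)$. There $\phi_{x_{t_n}}=s(\phi_{t_n})$ converges to $\phi_{x_{t_0}}$ up to conjugacy, so the function has the same value at $x_{t_n}$ and $x_{t_0}$ for large $n$. Together with \eqref{single}, this proves \eqref{goal}.

Return to the constant field $\F$. The class $\xi_Q\in H^1(U_{\F_Q},\mu_N)$ is invariant under $\mathrm{Gal}(\F_Q/\F)$, by \eqref{xi}. The module $\mu_N=\F_Q^*$ is cohomologically trivial for this group, so $\xi_Q$ comes from $H^1(U,\mu_N)=\cO(U)^*/N$. Thus some unit on $U$ has the value $F(x_t)^h$ at every $t\in U(\F_Q)$. This holds for all $Q$, and $\cO(U)^*\otimes\Zh'$ is compact.
\end{proof}

\medskip
{\it Profinite exponents.} Let $\mathcal B\subset\Zh'$ be the additive group generated by the elements $q^a$, for $a\in\Zh$. It does not change if $q$ is replaced by a power.

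\begin{lemma}\label{digits}
Let $w$ be a place of $K$ outside $U$. If $u_1,\dots,u_r\in\cO(U)^*\otimes\Zh'$ satisfy $\sum_ju_j(t)=1$ for all $t\in U(\Fb)$, then $w(u_j)\in\mathcal B$ for some $j$.
\end{lemma}

\begin{proof}
We may assume that $w$ is $\F$-rational and that $U^+=U\cup\{w\}$ is affine. We begin with an observation.

{\it Let $\omega_1,\dots,\omega_n$ be rational $1$-forms whose orders at $w$ are distinct and different from $-1$ modulo $q^L$. Then some $f\in\cO(U^+)$ with $f(w)\neq0$ satisfies $\cC^L(f\omega_i)=0$ for all $i$.}

Let $z$ be a uniformizer at $w$. Multiplying by $q^L$-th powers, we may assume that the orders $v_i$ satisfy $0\leq v_i<q^L-1$. Try $f=1+\sum_iy_i^{q^L}z^{q^L-1-v_i}$. The conditions are linear equations in the $y_i$ over the local ring at $w$. Modulo $z$, the entries of their matrix are the coefficients of $z^{v_i}dz$ in $\omega_j$, so it is triangular and invertible. Solve them, and clear the poles of $f$ on $U$ with a $q^L$-th power which is a unit at $w$. This proves the observation.

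Suppose that no $w(u_j)$ lies in $\mathcal B$. Fix generators of $\cO(U)^*$, and let $k$ be a large factorial. Expanding exponents modulo $q^k-1$ in base $q$, we see that $u_j$ agrees modulo $(q^k-1)$-th powers with a unit
$$
\widetilde u_j=\prod_{e=0}^{k-1}\psi_{j,e}^{\,q^e},
$$
where the $\psi_{j,e}$ lie in a finite set $\Psi$ of units, containing $1$ and independent of $k$.

The Cartier operator divides pole orders by $q$, up to rounding. So there is a finite-dimensional space $\Omega\subset\Omega^1(U)$ which is {\it absorbing} for $\Psi$: it is stable under the operators $\cC(\psi\,\cdot)$ for $\psi\in\Psi$, and each form is sent into $\Omega$ by all sufficiently long composites of them. Choose $c$ larger than all $|w(\psi)|$ for $\psi\in\Psi$ and all $|w(\omega)|$ for nonzero $\omega\in\Omega$. Choose $L$ with $q^L>(q+2)c$.

Fix $j$ and put $n_e=w(\psi_{j,e})$. Call a position $0\leq e\leq k-L$ {\it bad} if $\sum_{i<L}n_{e+i}q^i$ is congruent modulo $q^L$ to an integer $b_e$ with $|b_e|\leq c$, and {\it good} otherwise. Put $b_e=0$ for all $e\leq k$ which are not bad. If $e$ and $e+1$ are bad, then $n_e-b_e+qb_{e+1}$ is divisible by $q^L$, hence zero. Moreover
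$$
w(u_j)\equiv b_0+\sum_{e=0}^{k-1}(n_e-b_e+qb_{e+1})q^e\pmod{q^k-1}.
$$
If the number of good positions were bounded for infinitely many $k$, the right side would have boundedly many nonzero terms, with bounded coefficients. The compactness of $\Zh$ would then give $w(u_j)\in\mathcal B$. So the number of good positions tends to infinity.

If $e$ is good for $j$, the observation gives $f\in\cO(U^+)$ with $f(w)\neq0$ and
\begin{equation}\label{kill}
\cC^L\Bigl(f\prod_{i<L}\psi_{j,e+i}^{\,q^i}\cdot\Omega\Bigr)=0.
\end{equation}
It also gives such a function $f_0$ with $\cC^L(f_0\omega)=0$ for all $\omega\in\Omega\cap\Omega^1(U^+)$. All these functions can be taken from a finite set $\Psi'$, containing $1$ and independent of $k$. Let $\Omega'$ be absorbing for $\Psi\Psi'$. Choose $L'$ such that any $L'$ operators from $\Psi$ send $\Omega'$ into $\Omega$.

For $k$ large, choose positions $e_0,\dots,e_r$ in $[L',k-L]$, more than $L+L'$ apart, with $e_j$ good for $j\geq1$. Let $f_j$ satisfy \eqref{kill} at $e_j$, and put $f=\prod_{j=0}^rf_j^{\,q^{e_j}}$. The operator $\cC^k(\widetilde u_jf\,\cdot)$ is a composite of $k$ operators from $\Psi\Psi'$, one for each position. The $L'$ operators before $e_j$ send $\Omega'$ into $\Omega$, and the next $L$ kill $\Omega$. So the composite kills $\Omega'$ and is locally nilpotent. In the same way $\cC^k(f\,\cdot)$ is locally nilpotent on $\Omega^1(U^+)$. Applying (D) to $U^+$ and to $U$, we obtain
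$$
-f(w)=\sum_{t\in U(\F_{q^k})}f(t)=\sum_{j=1}^r\ \sum_{t\in U(\F_{q^k})}\widetilde u_j(t)f(t)=0.
$$
This is a contradiction.
\end{proof}

\begin{proposition}\label{const}
There is a non-constant $\pi\in\Kb(X)$ which maps almost every point of $\mathcal H$ into $\mathbb P^1(\Fb)$.
\end{proposition}

\begin{proof}
Let $F\in\mathcal U$ be non-constant. We first show that, for some $n\geq1$,
\begin{equation}\label{exp}
F(x_t)^n=\prod_{j=0}^mg_j(\mathrm{Fr}^{a_j}t)\qquad(t\in U(\Fb)),
\end{equation}
with $g_j\in\cO(U)^*$, $a_0=0$, and $a_j\in\Zh$ pairwise distinct modulo $\Z$.

Choose $F'\in\mathcal U$ independent of $F$ modulo $K^*$. After replacing both by powers, Proposition \ref{unit} applies with $h=1$ to the group $\Gamma\simeq\Z^2$ which they generate. Write $\gamma(x_t)=u_\gamma(t)$ for $\gamma\in\Gamma$. Let $w$ be a place outside $U$. We claim that $\Gamma_w=\{\gamma:w(u_\gamma)\in\mathcal B\}$ has finite index.

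If not, $\Gamma$ has a basis $F_1,F_2$ with $\Gamma_w\subset F_2^{\Z}$. Let $\sum_aP_a(F_2)F_1^a=0$ be their irreducible relation over $K$. The polynomials $P_a$ have no common factor, because $F_2$ is not constant. So $\sum_aR_aP_a=1$ for suitable polynomials $R_a$. Multiplying the relation by $\sum_aR_a(F_2)F_1^{-a}$ gives
$$
1=\sum_{a\neq0,\ b}c_{ab}F_1^aF_2^b,\qquad c_{ab}\in K.
$$
Evaluate at $x_t$, over an open set where the nonzero $c_{ab}$ are units. No term has its valuation at $w$ in $\mathcal B$, contrary to Lemma \ref{digits}. This proves the claim.

So a multiple of the divisor of $u_F$ has coefficients in $\mathcal B$. The divisor map on $\cO(U)^*/\F^*$ is injective and hence has a rational left inverse. A power of $u_F$ is therefore a product of terms $g^{q^a}$ with $g\in\cO(U)^*$ and $a\in\Zh$. Collecting terms and raising to a power of $q$ gives \eqref{exp}.

The points $(\mathrm{Fr}^{a_j}t)_j$ are Zariski dense in $U^{m+1}$. Using a non-constant function, it suffices to check this when $U$ is open in $\mathbb A^1$. For a large factorial $k$, the residues $e_j\in[0,k)$ of the $a_j$ are far from each other and from $k$. For a given polynomial $\Phi\neq0$, the polynomial $\Phi(t^{q^{e_0}},\dots,t^{q^{e_m}})$ is then nonzero and has degree less than $|U(\F_{q^k})|$.

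Now fix $F$. By \eqref{star}, some $g_j$ with $j\geq1$ is not constant. Put $\pi=F^n/g_0$. Let $F'\in\mathcal U$ be any non-constant function, with an expansion \eqref{exp} given by $n'$ and $g'_j$. We may assume that both expansions have the same $a_j$, by inserting trivial factors and lowering the $a_j$ with $j\geq 1$ by integers. By density, the equation of the curve $(F^n,F'^{\,n'})(X)$, with coefficients evaluated at $t_0$, is satisfied by $(\prod g_j(t_j),\prod g'_j(t_j))$ identically on $U^{m+1}$.

Take $t_0$ generic and the other $t_j$ in $U(\Fb)$. We find that the image of $(\pi,F'^{\,n'}/g'_0)\colon X_{\Kb}\ra\mathbb P^1\times\mathbb P^1$ has infinitely many points over $\Fb$, so it is defined over $\Fb$. Hence $\pi$ maps the zeros and poles of $F'$ into $\mathbb P^1(\Fb)$. Now apply \eqref{supp}.
\end{proof}

We can now finish the proof of the Main Theorem. Extracting $p$-th roots, we may assume that $\pi$ is separable. Let $\Sigma=\pi^{-1}\mathbb P^1(\Fb)$, and let $W_1\subset(\mathbb P^1)^{2g+2}$ be the image of $W_0$ under $\pi$ in each coordinate. No coordinate is constant on $W_0$. By Lemma \ref{hasse}(b) and Proposition \ref{const}, $W_1$ has a dense set of points over $\Fb$, so it is defined over $\Fb$. It is generically finite over its first $g+2$ coordinates. Hence a general point of $W_0$ with $a_0,\dots,a_g,b_0\in\Sigma$ maps to a smooth point of $W_1(\Fb)$, where the tangent space is defined over $\Fb$.

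Let $\omega_1,\dots,\omega_g$ be a basis of the regular $1$-forms on $X$, and put $\mathbf w=(\omega_i/d\pi)_i$. Since $\sum a_i-\sum b_i$ vanishes in $J$ on $W_0$, that tangent space satisfies the $g$ equations
$$
\sum_{i=0}^g\mathbf w(a_i)\,d\pi(a_i)=\sum_{i=0}^g\mathbf w(b_i)\,d\pi(b_i).
$$
At a general point $\mathbf w(a_1),\dots,\mathbf w(a_g)$ are independent. As $\dim W_1=g+2$, these equations define the tangent space. Therefore the coordinates of $\mathbf w(a_0)$ in the basis $\mathbf w(a_1),\dots,\mathbf w(a_g)$ lie in $\Fb$.

Fix general $a_1,\dots,a_g,b_0\in\Sigma$ and let $a_0$ vary in $\Sigma$. In suitable coordinates, the canonical image of $X_{\Kb}$ then has infinitely many points over $\Fb$, and so it is defined over $\Fb$. As $X$ is not hyperelliptic, it is isotrivial. Thus \eqref{star} is impossible for a non-isotrivial curve, and Lemma \ref{finite} completes the proof.\qed

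\begin{proof}[Proof of the Corollary]
Let $\Pi_n$ be a decreasing basis of open characteristic subgroups of $\pi_1(X_{\Kb})$. The $K$-models of the corresponding covers are given by the sections of $\pi_1(X)/\Pi_n\ra G_K$. Let $S_n$ be the set of sections whose model has points over every $K_v$. These sections are unramified outside a fixed finite set of places. At each place they have finitely many possible restrictions, as $X(K_v)$ is compact. So $S_n$ is finite, by Hermite's theorem. If no $S_n$ were empty, an element of $\varprojlim S_n$ would be a section of \eqref{fund}. It would be a Selmer section, again by compactness, and the Main Theorem would give a point of $X(K^{\pf})$.
\end{proof}

\begin{remark}
The point $P$ attached to a Selmer section has the same reduction as $x_v$ for almost all $v$. We have not shown that $P=x_v$, which would follow from the injectivity of the local section map. Nor have we shown that every section of \eqref{fund} is a Selmer section. By the Main Theorem, that assertion is now equivalent to the full section conjecture for non-isotrivial projective curves over global function fields.
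\end{remark}

\end{document}
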